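\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\RR}{\mathcal R}
\newcommand{\ep}{\epsilon}
\newcommand{\wt}{w^{\mathrm t}}
\newcommand{\sw}{\mathrm{sw}}
\newcommand{\Id}{\mathrm I}
\newcommand{\nn}[1]{[\![#1]\!]}
\newcommand{\av}[1]{\langle #1\rangle}
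\newcommand{\ol}{\overline}
\DeclareMathOperator{\Div}{div}
\allowdisplaybreaks

\begin{document}
\title[Local dissipation of the Els\"asser energies]{Prescribed local dissipation of the Els\"asser energies for the ideal MHD equations up to the Onsager exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the ideal magnetohydrodynamics (MHD) equations on $\TT^3$ and prove a local form of the flexible part of the Onsager-type conjecture for the Els\"asser energies. We construct weak solutions that lie in $C^\beta$ for every $\beta<1/3$ and have both Els\"asser energies and both local dissipation rates prescribed. The rates may be any smooth functions of $(x_1,x_2,t)$. In particular, there are solutions of this regularity that satisfy both local energy inequalities, dissipate the total energy and do not conserve the cross helicity. Uniqueness fails even when both energies are conserved locally. The proof uses waves whose polarization turns in such a way that the new stress does no work at leading order, together with a conservative change of the wave direction.
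\end{abstract}
\maketitle

\noindent\emph{Keywords}: Ideal MHD system; Onsager-type conjecture; Local energy inequality; Cross helicity.

\noindent\emph{Mathematics Subject Classification}: 35Q35, 76W05, 35D30.

\section{Introduction}

An incompressible, perfectly conducting fluid without viscosity is governed by the ideal MHD equations
\begin{equation}\label{MHD}
\left\{\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla p=b\cdot\nabla b,\\
&\partial_tb+u\cdot\nabla b=b\cdot\nabla u,\\
&\Div u=\Div b=0.
\end{aligned}\right.
\end{equation}
Here $u$ is the velocity, $b$ the magnetic field and $p$ the total pressure. We work on $\TT^3\times[0,T]$ with $\TT=\R/2\pi\ZZ$. The Els\"asser variables $z_\pm=u\pm b$ satisfy
\begin{equation}\label{Els}
\partial_tz_\pm+\Div(z_\pm\otimes z_\mp)+\nabla p=0,\qquad \Div z_\pm=0 .
\end{equation}

\begin{defn}[Weak solution]
A pair $(u,b)\in C^0(\TT^3\times[0,T])$ is a \emph{weak solution} of \eqref{MHD} if \eqref{Els} holds in distributions with $p=(-\Delta)^{-1}\Div\Div(z_+\otimes z_-)$. Its \emph{local dissipation rates} are the distributions
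\begin{equation}\label{Pi}
\Pi_\pm=-\partial_t\frac{|z_\pm|^2}{2}-\Div\Big(\frac{|z_\pm|^2}{2}\,z_\mp+p\,z_\pm\Big).
\end{equation}
The solution is \emph{locally dissipative} if $\Pi_+\ge0$ and $\Pi_-\ge0$.
\end{defn}

\subsection{Onsager-type conjecture}
The Els\"asser energies $E_\pm=\frac12\int_{\TT^3}|z_\pm|^2\dd x$ determine the total energy and the cross helicity:
\[
\mathcal E=\frac12\int_{\TT^3}(|u|^2+|b|^2)\dd x=\frac{E_++E_-}2,\qquad
\mathcal H_c=\int_{\TT^3}u\cdot b\dd x=\frac{E_+-E_-}2 .
\]
For the Euler equations, the threshold H\"older exponent for the conservation of energy is $1/3$ \cite{CET,Ise18,BDSV,GR}. Buckmaster and Vicol \cite{BV} conjectured the same threshold for $\mathcal E$ and $\mathcal H_c$. The rigid part is due to Caflisch, Klapper and Steele \cite{CKS}, and the same commutator argument gives $\Pi_\pm=0$ above the exponent $1/3$.

Non-conservative solutions with a non-trivial magnetic field were first found in classes of discontinuous functions \cite{BLN,BBV,FLS,FLS2}. Miao, Nie and Ye \cite{MNY} proved the flexible part of the conjecture. For each $\beta<1/3$ they constructed $C^\beta$ solutions, independent of $x_3$, that dissipate $\mathcal E$ and do not conserve $\mathcal H_c$. They also obtained infinitely many non-conservative solutions with the same data. H\"older solutions without symmetry and with non-zero magnetic helicity were constructed by Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP}. Giardi and Sz\'ekelyhidi raised the exponent of such solutions to any $\beta<1/5$ in \cite{GS1}, and then to any $\beta<1/3$ in \cite{GS2}.

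These H\"older results concern the integrals $E_\pm(t)$ and give no sign for $\Pi_\pm$. The natural admissibility condition, however, is local. When viscosity and resistivity both equal $\nu$, smooth solutions dissipate $|z_\pm|^2/2$ at the rate $\nu|\nabla z_\pm|^2$. Their strong $L^3$ limits as $\nu\to0$ therefore satisfy $\Pi_\pm\ge0$. The distributions $\Pi_\pm$ are the MHD versions of the Duchon--Robert defect \cite{DR}, and they play the role of the dissipation rates in the Politano--Pouquet laws \cite{PP}. One is thus led to ask whether the flexible part of the conjecture holds among locally dissipative solutions.

For the Euler equations this question is known as the strong Onsager conjecture. Isett \cite{Ise22} constructed Euler flows satisfying the local energy inequality for $\beta<1/15$, and De Lellis and Kwon \cite{DK} did so for $\beta<1/7$. Giri, Kwon and Novack \cite{GKN} reached every exponent below $1/3$ in the $L^3$-based Besov scale. Regarded as solutions of \eqref{MHD}, these flows have $b=0$ and $\mathcal H_c=0$.

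\subsection{The main results}
We answer the question in the whole range $\beta<1/3$, and in fact prescribe $\Pi_+$ and $\Pi_-$ independently. Write $C^{1/3-}=\bigcap_{\beta<1/3}C^\beta(\TT^3\times[0,T])$.

\begin{thm}\label{main}
Let $T>0$ and let $\mu_\pm\in C^\infty(\TT^3\times[0,T])$ be independent of $x_3$. Let $e_\pm:[0,T]\to(0,\infty)$ satisfy $e_\pm'=-\int_{\TT^3}\mu_\pm\dd x$. Then there are infinitely many mean-free weak solutions $(u,b)\in C^{1/3-}$ of \eqref{MHD}, all with the same initial data, such that
\[
\Pi_\pm=\mu_\pm\qquad\text{and}\qquad E_\pm(t)=e_\pm(t)\quad\text{for all }t\in[0,T].
\]
\end{thm}

The relation between $e_\pm$ and $\mu_\pm$ is forced by \eqref{Pi}. The choice $e_\pm=\mathsf e\pm\mathsf h$, $\mu_\pm=-(2\pi)^{-3}e_\pm'$ gives the following.

\begin{cor}\label{cor}
Let $\mathsf e,\mathsf h\in C^\infty([0,T])$ satisfy $\mathsf e>|\mathsf h|$ and $\mathsf e'\le-|\mathsf h'|$. Then there are infinitely many locally dissipative solutions in $C^{1/3-}$ with the same initial data, with $\mathcal E=\mathsf e$ and $\mathcal H_c=\mathsf h$.
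\end{cor}

\begin{rem}
Every locally dissipative solution satisfies $\mathcal E\ge|\mathcal H_c|$ and $\mathcal E'\le-|\mathcal H_c'|$. So the corollary covers all possible smooth profiles with $E_\pm>0$, and it contains Theorems 1.1 and 1.2 of \cite{MNY}. The case $\mu_\pm=0$ of Theorem \ref{main} shows that local conservation of both energies does not give uniqueness in $C^{1/3-}$.
\end{rem}

\begin{rem}
As in \cite{MNY}, our solutions are independent of $x_3$ and $b$ is vertical. Each of $z_+$ and $z_-$ is then an Euler flow, and the two flows share their horizontal part. Adding a large vertical constant to $b$ preserves \eqref{MHD} and $\Pi_\pm$, so the rates can also be realized with a nowhere vanishing magnetic field. Unlike the solutions in \cite{GS2}, ours have zero magnetic helicity. We do not treat rates that depend on $x_3$, and we do not reach the endpoint $\beta=1/3$.
\end{rem}

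The solutions with given rates are weakly dense in this symmetry class.

\begin{thm}\label{app}
Let $\mu_\pm$ be as in Theorem \ref{main}. Let $\tilde u,\tilde b\in C([0,T];L^2(\TT^3))$ be mean-free, divergence-free and independent of $x_3$, with $\tilde b$ vertical. Then $(\tilde u,\tilde b)$ is a limit in $C([0,T];H^{-1})$ of weak solutions in $C^{1/3-}$ with $\Pi_\pm=\mu_\pm$.
\end{thm}

\subsection{Main ideas}
We use convex integration \cite{DS} and the symmetry reduction of \cite{BLN,MNY}, now with two independent passive scalars. Following \cite{Ise22,DK}, we relax the equations by a stress $S$, and the energy balances by a density $\kappa$ and a current $\varphi$. Following \cite{CL,GR}, we let waves of different directions act at different times, and we absorb the resulting temporal oscillation in a Newton perturbation.

The difficulty is the following. Normalize the previous step to unit scales, and add a wave $w$ of amplitude one and frequency $\lambda$. The new stress $S'$ has size $\lambda^{-1}$. Hence the next wave has amplitude $\lambda^{-1/2}$ and can cancel a current of size $\lambda^{-3/2}$. But the work $S':\nabla w$ has size one, and it produces a current of size $\lambda^{-1}$. We therefore make this work vanish pointwise at leading order, in both energy balances. This rests on three observations.
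\begin{enumerate}
\item Consider a wave with profile $\cos y$, horizontal amplitude $a$ and scalar amplitudes $\rho_\pm$. Its leading work is $(a\dot a+\rho_\pm\dot\rho_\pm)\sin^2y$. So the horizontal wave can be turned on and off with no work, provided $a^2+\rho_\pm^2$ stay constant.
\item While the horizontal wave is off, the scalar stripes must change direction. An explicit Lipschitz deformation does this with a flux tangent to the level sets (Lemma \ref{switch}). Smoothing it at the relative scale $\lambda^{-1/2}$ leaves errors of the admissible sizes.
\item The linearization of the no-work conditions around this cycle has a right inverse, which also controls the mean stress and the two currents (Proposition \ref{linear}). We can thus solve the conditions to any order in a small parameter.
\end{enumerate}

\medskip
\noindent\textbf{Organization}: In Section \ref{sec2} we deduce Theorems \ref{main} and \ref{app} from an iterative proposition, which is proved in Section \ref{sec3}. The appendix contains the derivative estimates and the change of direction.

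\section{Proofs of Theorem \ref{main} and Theorem \ref{app}}\label{sec2}

\subsection{The iterative proposition}
From now on $x\in\TT^2$. We seek $z_\pm=(v,\theta_\pm)(x,t)$ with $v\in\R^2$, so that \eqref{Els} becomes
\begin{equation}\label{red}
\partial_tv+\Div(v\otimes v)+\nabla p=0,\qquad\partial_t\theta_\pm+\Div(\theta_\pm v)=0,\qquad\Div v=0 .
\end{equation}
Put $Z=(v,\theta_+,\theta_-)\in\R^4$. Quantities indexed by $\pm$ are treated as pairs, with componentwise operations, and the index is usually omitted. For $A=(A_v,A_+,A_-)$ and $A'$ in $\R^4$ we define the pairs
\[
(A\bullet A')_\pm=A_v\cdot A_v'+A_\pm A'_\pm,\qquad |A|^2=A\bullet A .
\]
A \emph{stress} is a $4\times2$ matrix $S$, with columns $S_1,S_2$, whose upper $2\times2$ block $S_v$ is symmetric. We write
\[
\Div S=\sum_i\partial_iS_i,\qquad S:\nabla Z=\sum_iS_i\bullet\partial_iZ,\qquad S\bullet A=(S_1\bullet A,\,S_2\bullet A).
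\]
The stress $\Id$ has the identity as upper block and zero lower rows. The operator $\Delta^{-1}$ annihilates constants. For $\R^4$-valued $G$, let $\RR G$ be the stress with upper block $\Delta^{-1}(\nabla G_v+\nabla G_v^{\mathsf T}-(\Div G_v)\mathrm{Id})$ and lower rows $\nabla\Delta^{-1}G_\pm$. Then $\Div\RR G=G-\fint G$. We denote the supremum norm by $\|\cdot\|_0$.

A \emph{subsolution with rate $\mu$} is a smooth tuple $(Z,p,S,\kappa,\varphi)$ such that, with $D=\partial_t+v\cdot\nabla$,
\begin{equation}\label{sub}
\left\{\begin{aligned}
&DZ+\Div(S+p\Id)=0,\qquad\Div v=0,\qquad\textstyle\fint Z=0,\qquad\fint p=0,\\
&D\kappa+S:\nabla Z+\Div\varphi=-\mu .
\end{aligned}\right.
\end{equation}
Here $\kappa$ is a pair of scalars and $\varphi$ a pair of planar vector fields. Multiplying the first equation by $Z$ and adding the second gives
\begin{equation}\label{cons}
\partial_t\Big(\frac{|Z|^2}2+\kappa\Big)+\Div\Big(\Big(\frac{|Z|^2}2+\kappa+p\Big)v+S\bullet Z+\varphi\Big)=-\mu .
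\end{equation}

We call a function \emph{tame} if its derivatives of order $n$ are bounded by $e^{C(n+1)^2}$ for some $C$ and all $n$. Cut-offs built from $e^{-1/x}$ are tame, and all cut-offs below are chosen tame.

\medskip
\noindent\emph{Parameters.} Stage $q$ has a length $\ell_q\in(0,1)$, a speed $U_q>0$, a number $\sigma_q\ge1$ and an integer $N_q\ge5$, with $N_{q+1}\ge N_q$. We set
\begin{equation}\label{par}
\ep_q=\ell_q^{1/N_q^2},\qquad\tau_q=\frac{\ell_q}{U_q},\qquad\ell_{q+1}=\ep_q^{3N_q+1}\ell_q,\qquad U_{q+1}=\ep_q^{N_q-3}U_q .
\end{equation}
Then $\ell_{q+1}\ge\ell_q^2$ and $\ep_{q+1}\ge\ep_q^2$. With $\gamma(N)=\frac{N-3}{3N+1}$ we assume
\begin{equation}\label{Urange}
\ell_q^{\gamma(N_q)}\le U_q\le\ell_q^{-1}.
\end{equation}
This passes from $q$ to $q+1$, because $U_{q+1}/U_q=(\ell_{q+1}/\ell_q)^{\gamma(N_q)}$ and $\gamma$ is increasing.

Extend $\mu=(\mu_+,\mu_-)$ to a function in $C_c^\infty(\TT^2\times\R)$. Let $\mu_q$ be obtained from $\mu$ by a smooth space-time Fourier cut-off, equal to $1$ for frequencies below $\ell_q^{-1/3}$ and to $0$ above $2\ell_q^{-1/3}$. For a subsolution on $I_q=[-2\tau_q,T+2\tau_q]$ with velocity $v_q$ we put
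\[
\nn f_q=\sup_{n\ge0}e^{-\sigma_qn^2}\max\big\{\|Y_1\cdots Y_nf\|_0:\ Y_i\in\{\tau_q(\partial_t+v_q\cdot\nabla),\,\ell_q\partial_1,\,\ell_q\partial_2\}\big\}.
\]
We say that it is \emph{of level $q$} if its rate is $\mu_q$ and
\begin{equation}\label{ind}
\nn{\nabla Z_q}_q\le\tau_q^{-1},\qquad\nn{S_q}_q,\ \nn{\kappa_q}_q\le\ep_qU_q^2,\qquad\nn{\varphi_q}_q\le\ep_qU_q^3,\qquad\nn{v_q}_q\le\ell_q^{-1/3}U_q .
\end{equation}

\begin{prop}\label{iter}
For each $N\ge5$ there is $C_N\ge10$, depending only on $N,T,\mu$, with the following property. Let $N_q=N$ and $\sigma_{q+1}=\sigma_q+C_N$. Assume \eqref{Urange} and
\begin{equation}\label{small}
B_q^{C_N}\ep_q\le1,\qquad\text{where }B_q=e^{\sigma_q}(1+|\log\ep_q|).
\end{equation}
Then to each subsolution of level $q$ one can assign a subsolution of level $q+1$ with
\begin{equation}\label{incr}
\nn{Z_{q+1}-Z_q}_{q+1}\le\ep_q^{-1}U_q,\qquad\|Z_{q+1}-Z_q\|_{C_tH^{-1}}\le\ep_q^{3/2}U_q .
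\end{equation}
The assignment is continuous in $C^\infty$. For $t_0\ge0$, the new subsolution on $\{t\le t_0\}$ depends only on the old one on $\{t\le t_0+\tau_q\}$.
\end{prop}

\begin{prop}\label{limit}
For each $N_0\ge5$ there is $K_{N_0}$, depending also on $T$ and $\mu$, with the following property. Suppose that $|\log\ell_0|\ge K_{N_0}\sigma_0$ and that \eqref{Urange} holds for $q=0$. Then each subsolution of level $0$ yields a mean-free solution $Z\in C^{1/3-}$ of \eqref{red} with $\Pi_\pm=\mu_\pm$ and
\begin{equation}\label{close}
\|Z-Z_0\|_0\le2\ep_0^{-1}U_0,\qquad\|Z-Z_0\|_{C_tH^{-1}}\le2\ep_0^{3/2}U_0 .
\end{equation}
The solution depends continuously in $C^0$ on the subsolution, and $Z(\cdot,0)$ depends only on the restriction of the subsolution to $\{t\le2\tau_0\}$.
\end{prop}

\noindent\textbf{Proposition \ref{iter} implies Proposition \ref{limit}.}
As long as $N_q=N$, each step multiplies $|\log\ell_q|$ by $1+(3N+1)/N^2$ and adds $C_N$ to $\sigma_q$. So there is $K_N$ such that, once $|\log\ell_q|\ge K_N\sigma_q$, condition \eqref{small} holds at this and all later stages with this $N$. Moreover $|\log\ell_q|/\sigma_q\to\infty$ along such stages. We therefore keep $N$ fixed until this ratio exceeds $K_{N+1}$, and then pass to $N+1$. This defines parameters, independent of the subsolution, for which \eqref{small} always holds and $N_q\to\infty$. Consequently
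\[
U_q=\ell_q^{1/3+o(1)},\qquad\ell_{q+1}=\ell_q^{1+o(1)}\le\ell_q/2,\qquad\ep_q=\ell_q^{o(1)} .
\]
By \eqref{par}, $U_{q+1}\le\ep_q^2U_q$ and $\ep_{q+1}^{-1}U_{q+1}\le U_q$. Hence \eqref{incr} shows that $Z_q$ converges uniformly to some $Z$ satisfying \eqref{close}. The $v_q$ are uniformly bounded, and $e^{\sigma_{q+1}}\le\ep_{q+1}^{-1}\le\ep_q^{-2}$. So \eqref{incr} and interpolation give
\[
\|Z_{q+1}-Z_q\|_{C^\beta_{x,t}}\lesssim\ep_q^{-3}U_q\ell_{q+1}^{-\beta}=\ell_q^{1/3-\beta+o(1)},
\]
which is summable for every $\beta<1/3$. Finally $S_q,\kappa_q,\varphi_q\to0$ and $\mu_q\to\mu$ uniformly, and $p_q=(-\Delta)^{-1}\Div\Div(v_q\otimes v_q+S_{q,v})$ converges in $C_tL^2$. Passing to the limit in \eqref{sub} and \eqref{cons} gives \eqref{red} and $\Pi_\pm=\mu_\pm$. The last assertions follow from the uniformity of \eqref{incr} and from $\sum_q\tau_q\le2\tau_0$. \qed

\subsection{Proof of Theorem \ref{main}}
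We build a subsolution of level $0$ in which small scalar bumps store the energy and thin jets transport it. Let $\delta^{-1}$ be a large integer, and set
\[
m=\delta^{-8},\qquad\ell_0=\delta^{30},\qquad U_0=\delta^{1/4},\qquad N_0=20,\qquad\text{so that }\ep_0=\delta^{3/40}.
\]
Constants in this proof do not depend on $\delta$. A bar denotes the mean over $y\in\TT^2$. If $\ol G=0$, then
\begin{equation}\label{osc}
\Big|\fint G(x,mx)\dd x\Big|+\big\|\nabla\Delta^{-1}[G(x,mx)]\big\|_0\lesssim\delta^4\|(G,\nabla_xG)\|_0 .
\end{equation}
Indeed, with $P=\nabla_y\Delta_y^{-1}G$ we have $mG(x,mx)=\Div[P(x,mx)]-(\Div_xP)(x,mx)$. Splitting the kernel of $\nabla\Delta^{-1}$ at distance $1/m$ gives the factor $m^{-1}\log m\lesssim\delta^4$.

We fix the following tame functions.
\begin{itemize}
\item $f$ is even and $\tilde f$ is odd, both supported in $(-1,1)$, with $\int f=0$ and $\int f\tilde f^2=2\pi$. We let $f_\delta,\tilde f_\delta$ be the $2\pi$-periodizations of $\delta^{-1}f(\cdot/\delta^3)$ and $\delta^{-1}\tilde f(\cdot/\delta^3)$.
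\item $g_1,g_2$ are $1$-periodic with disjoint supports, and $\int_0^1g_i^3=1$.
\item $F_1,F_2$ have disjoint supports in $(2,4)^2\subset\TT^2$, with $\ol{F_i}=0$ and $\ol{F_i^2}=2$.
\item $g$ vanishes for $t\le T/2$, and $g(T)=1$.
\end{itemize}
Let $\alpha\in[0,\pi]$ and $d\in[-\eta,\eta]^2$ be parameters, where $\eta>0$ is small and fixed. Put
\[
\mathsf j=-\nabla\Delta^{-1}\mu_0,\qquad A(t)=\Big((2\pi)^{-3}e(0)+d-\int_0^t\!\fint\mu_0\Big)^{1/2}.
\]
For small $\delta$, both components of $A$ are bounded below on $I_0$. Choose a constant $C_0\ge1+2\|\mathsf j\|_0$. With $\mathbf e_1,\mathbf e_2$ the standard basis of $\R^2$, define
\begin{align*}
W(x,t,y)={}&\sum_{i=1}^2g_i(t/\delta)\Big(f_\delta(y_{3-i})\mathbf e_i,\ \tilde f_\delta(y_{3-i})(C_0+2\mathsf j_i)^{1/2}\Big)\\
&+\Big(0,\ A(t)\big(\cos(\alpha g(t))F_1(y)+\sin(\alpha g(t))F_2(y)\big)\Big).
\end{align*}
Then $\ol W=0$, $\Div_yW_v=0$ and $W_v\cdot\nabla_yW=0$, while $W_v$ and $\ol{W\otimes W_v}$ do not depend on $x$. Thus $E=\partial_tW+W_v\cdot\nabla_xW$ has $\ol E=0$. In $C^2_x$ we have $W=O(\delta^{-1})$, $E=O(\delta^{-2})$ and $\frac12\ol{|W|^2}=A^2+O(\delta)$. Since $\frac12\ol{|W|^2W_v}=\sum_ig_i^3\,(\mathsf j_i+\mathrm{const})\mathbf e_i$,
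\[
\ol{W\bullet E}+\mu_0=\partial_t\big(\tfrac12\ol{|W|^2}-A^2\big)+\sum_i\big(g_i(t/\delta)^3-1\big)\partial_i\mathsf j_i .
\]
An integration by parts in time shows that $\hat\kappa=-\int_0^t(\ol{W\bullet E}+\mu_0)$ is $O(\delta)$ in $C^2_x$.

Now evaluate at $y=mx$. Let $c(t)=\fint W\dd x$, so that $c_v=0$ and $c'=\fint E\dd x$. Define
\begin{gather*}
Z_0=W-c,\qquad p_0=0,\qquad S_0=-\RR E,\qquad G=W\bullet(E-c')-\ol{W\bullet E}+W_v\cdot\nabla\hat\kappa,\\
\kappa_0=\hat\kappa-\int_0^t\!\fint G,\qquad\varphi_0=-S_0\bullet W-\nabla\Delta^{-1}G .
\end{gather*}
Since $S_0:\nabla Z_0=\Div(S_0\bullet W)+W\bullet(E-c')$, this is a subsolution with rate $\mu_0$. By \eqref{osc},
\[
\|(c,c',S_0)\|_0\lesssim\delta^2,\qquad\|(\kappa_0,\varphi_0)\|_0\lesssim\delta\ll\ep_0U_0^3 .
\]
Also $\|v_0\|_0\lesssim\delta^{-1}$ and $\|\nabla Z_0\|_0\lesssim\delta^{-12}$. All functions involved vary on scales at least $\delta^{11}$. More precisely, the space-time derivatives of order $n$ of $\nabla Z_0,S_0,\kappa_0,\varphi_0$ are bounded by $\delta^{-12-11n}e^{C(n+1)^2}$, and those of $v_0$ by $\delta^{-1-11n}e^{C(n+1)^2}$. Applying $n\ge1$ of the operators in $\nn\cdot_0$ therefore gives at most $\delta^{17n-12}e^{\sigma_0n^2}$, with $\sigma_0$ independent of $\delta$. So \eqref{ind} holds for small $\delta$.

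Proposition \ref{limit} gives solutions $Z^{d,\alpha}$ with $\Pi_\pm=\mu_\pm$ and $\|Z^{d,\alpha}-Z_0\|_0\le2\delta^{7/40}$. They depend continuously on $(d,\alpha)$, and their initial data do not depend on $\alpha$. Moreover
\[
\tfrac12\fint|Z^{d,\alpha}(x,0)|^2\dd x=(2\pi)^{-3}e(0)+d+r(d),
\]
where $r$ is continuous and tends to $0$ uniformly as $\delta\to0$. By Brouwer's theorem there is $d$ with $d+r(d)=0$. For this $d$ we have $E_\pm(0)=e_\pm(0)$, and \eqref{Pi} gives $E_\pm=e_\pm$ on $[0,T]$. At time $T$ the bumps for $\alpha=0$ and $\alpha=\pi$ have opposite signs, so $Z^{d,0}\ne Z^{d,\pi}$ for small $\delta$. The set $\{Z^{d,\alpha}:\alpha\in[0,\pi]\}$ is connected in $C^0$ and is not a point. Hence it is infinite. \qed

\subsection{Proof of Theorem \ref{app}}
By density we may assume that $(\tilde u,\tilde b)$ corresponds to a field $Z_0$ that is a trigonometric polynomial in $x$ and a polynomial in $t$. Put $p_0=0$ and
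\[
S_0=-\RR(\partial_tZ_0+v_0\cdot\nabla Z_0),\quad G=\mu_0+S_0:\nabla Z_0,\quad\kappa_0=-\int_0^t\!\fint G,\quad\varphi_0=-\nabla\Delta^{-1}G .
\]
The derivatives of order $n$ of this subsolution are bounded by $\ell_0^{-n/3}e^{C(n+1)^2}$, with $C$ independent of $\ell_0$. Take $N_0=5$ and $U_0=\ep_0^{-1}$. Then \eqref{ind} holds with a fixed $\sigma_0$ for all small $\ell_0$. By \eqref{close}, $\|Z-Z_0\|_{C_tH^{-1}}\le2\ep_0^{1/2}$, which tends to $0$ with $\ell_0$. \qed

\section{Proof of Proposition \ref{iter}}\label{sec3}

We drop the index $q$, except on $\mu_q$. Constants $C$ depend only on $N,T,\mu$. Given a finite family $\mathcal Y$ of vector fields, we write $f\in\OO(A)$ if for some $C$
\begin{equation}\label{class}
\|Y_1\cdots Y_nf\|_0\le A\,M_n(C),\qquad M_n(C)=B^{C(n+1)}e^{(\sigma+C)n^2},
\end{equation}
for all $n\ge0$ and all $Y_i\in\mathcal Y$. The rules for these classes are collected in Lemma \ref{calc}. Only finitely many constants $C$ occur, and none of them depends on $C_N$. By \eqref{small}, we may therefore assume that $B^C\ep$ is small for each of them.

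An integer $L=L(N)$ is chosen in Step 5. We write $f\equiv g$ if $f-g\in\OO(\ep^{L-c})$, with $c$ depending on $N$ but not on $L$.

We shall use the following identity twice. Let $\mathsf D$ be a derivation, let $\Div w_v=0$, and suppose that
\begin{equation}\label{weq}
\mathsf Dw+w_v\cdot\nabla Z+\Div(w\otimes w_v+S'-S+\pi\Id)=r .
\end{equation}
Multiplying by $w$ and using the Leibniz rule, we get
\begin{equation}\label{id}
\begin{aligned}
S':\nabla(Z+w)={}&\mathsf D\tfrac{|w|^2}2+(S'+w\otimes w_v):\nabla Z\\
&+\Div\big((\tfrac{|w|^2}2+\pi)w_v+S'\bullet w\big)-w\bullet(\Div S+r).
\end{aligned}
\end{equation}

\medskip
\noindent\emph{Step 1: The new rate and rescaling.}
Write $\mu_{q+1}-\mu_q=\partial_t\alpha+\Div\alpha'$ with $(\alpha,\alpha')=\nabla_{t,x}\Delta_{t,x}^{-1}(\mu_{q+1}-\mu_q)$. The Fourier transform of $\mu$ decays rapidly, so $\|(\alpha,\alpha')\|_0\le C\ell^2$. Replacing $(\kappa,\varphi)$ by $(\kappa-\alpha,\varphi-\alpha'+\alpha v)$ gives a subsolution with rate $\mu_{q+1}$.

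The functions $\mu_{q+1},\alpha,\alpha'$ have frequencies at most $2\ell^{-2/3}$. Take $\mathcal Y=\{\tau D,\ell\partial_1,\ell\partial_2\}$. By \eqref{Urange} and \eqref{ind}, $Y(\ell^{-2/3}(x,t))\in\OO(1)$ for all $Y\in\mathcal Y$. Bernstein's inequality and Lemma \ref{calc}(i) then give $\mu_{q+1}\in\OO(1)$ and $\alpha,\alpha'\in\OO(\ell^2)$.

We now measure lengths in units of $\ell$, times in units of $\tau$, and $Z$ in units of $U$. The torus then has side $2\pi/\ell$, and $\mathcal Y=\{D,\partial_1,\partial_2\}$. Let $\mu$ denote the rescaled $\mu_{q+1}$. Since $\ell U^{-3}\le\ell^{1-3\gamma(N)}\le\ep^{2N}$, we have \eqref{sub} with
\begin{equation}\label{data}
\nabla Z\in\OO(1),\qquad S,\kappa,\varphi\in\OO(\ep),\qquad\mu\in\OO(\ep^{2N}),\qquad v\in\OO(\ell^{-1/3}).
\end{equation}

\medskip
\noindent\emph{Step 2: The equations for the profiles.}
We introduce a fast time $s\in\R/4\ZZ$ and a fast phase $y\in\TT$, and add $\partial_s,\partial_y$ to $\mathcal Y$. The mean in $s$ is $\av\cdot$, the mean in $y$ is a bar, and a dot is $\partial_s$. The operator $\partial_y^{-1}$ gives the mean-free primitive. The operators $D$ and $\nabla$ act at fixed $(s,y)$.

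Let $k_0,\dots,k_3$ be $(1,0),(1,1),(0,1),(-1,1)$, and let $k_{j+4}=k_j$ and $\mathsf t_j=k_j^\perp/|k_j|$. We call the intervals $|s-j|\le\frac14$, $j\in\ZZ$, the \emph{windows}. Let $\omega(s)=\exp(-1/(1-16s^2))$ for $|s|<\frac14$ and $\omega=0$ otherwise. Define the $1$-periodic functions
\[
a(s)=s\,\omega(s)\quad(|s|\le\tfrac12),\qquad\rho_\pm=(c_\pm-a^2)^{1/2},\qquad(c_+,c_-)=(2,3).
\]
The unknown is $X=(\chi,\psi,\vartheta)$. Here $\chi=(\chi_0,\chi_+,\chi_-)(x,t,s)$ has $\av\chi=0$, and
\[
\psi=\sum_{n\ge1}\psi_n(x,t,s)\sin ny,\qquad\vartheta_\pm=\sum_{n\ge1}\vartheta_{\pm,n}(x,t,s)\sin ny
\]
are finite sums. We require that $\psi$, and $\vartheta_n$ for $n\ge2$, vanish outside the windows.

\smallskip
\noindent\textbf{Newton perturbation and phases.} Put
\[
\wt=\ep(\nabla^\perp\chi_0,\chi_+,\chi_-),\qquad\tilde Z=Z+\wt,\qquad\tilde v=v+\wt_v,\qquad\DD=\ep^{-2}\partial_s+\partial_t+\tilde v\cdot\nabla .
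\]
For $|s-j|\le1$, let $\phi_j(x,t,s)$ solve $\DD\phi_j=0$ with $\phi_j=k_j\cdot x$ at $s=j$. Then $\xi_j=\nabla\phi_j$ satisfies
\begin{equation}\label{xi}
\DD\xi_j=-(\nabla\tilde v)^{\mathsf T}\xi_j,\qquad\xi_j|_{s=j}=k_j .
\end{equation}
For $|s-j|<\frac12$ let $\zeta=\xi_j^\perp/|k_j|$. Note that $\Div\zeta=0$.

\smallskip
\noindent\textbf{Profile of the Nash perturbation.} Put
\[
\Psi=a\sin y+\psi,\qquad\Theta_\pm=\rho_\pm\sin y+\vartheta_\pm,\qquad W=(\Psi_y\zeta,\ \partial_y\Theta_+,\ \partial_y\Theta_-),
\]
and define the moments
\[
\tilde S=\ol{W\otimes W_v},\qquad\tilde\kappa=\tfrac12\ol{|W|^2},\qquad\tilde\varphi=\tfrac12\ol{|W|^2W_v}.
\]
The leading error of the wave, and the flux that balances it, will be
\begin{equation}\label{E}
E=\DD W+W_v\cdot\nabla(\tilde Z+W)-(\zeta\cdot\nabla\Psi)W_y-\Div\tilde S,\qquad H=-\partial_y^{-1}E .
\end{equation}
For any function $F$, integration by parts in $y$ gives $\ol{W_v\cdot\nabla F-(\zeta\cdot\nabla\Psi)F_y}=\Div\ol{FW_v}$. Taking $F=W$ shows that $\ol E=0$. Taking $F=\frac12|W|^2$ shows that
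\begin{equation}\label{meanwork}
\ol{H\bullet W_y}=\ol{E\bullet W}=\DD\tilde\kappa+\tilde S:\nabla\tilde Z+\Div\tilde\varphi .
\end{equation}
Both $H$ and $W_y$ are finite sine sums. Hence so is
\[
Q=\ep^2\,\frac{H\bullet W_y}{\sin y}=\sum_{n\ge1}Q_n\sin ny,\qquad\text{and}\qquad Q_1=2\ep^2\,\ol{H\bullet W_y}.
\]
Outside the windows $E=\DD W$ is a multiple of $\cos y$, so $Q_n=0$ there for $n\ge2$.

\smallskip
\noindent\textbf{The system.} Let $c_0=\frac14\int_0^1a^2$, and put
\[
\Sigma=\tilde S+\wt\otimes\wt_v-S-c_0\Id,\qquad G=D\wt+\wt_v\cdot\nabla Z+\Div\Sigma .
\]
We have $D\nabla^\perp\chi_0=\nabla^\perp D\chi_0+\nabla^\perp\chi_0\cdot\nabla v$ and $\nabla^\perp\chi_0\cdot\nabla v=\partial_1(\chi_0\partial_2v)-\partial_2(\chi_0\partial_1v)$. Let $\mathsf M$ be the matrix $\Sigma_v+2\ep\chi_0(\partial_2v,-\partial_1v)$. Then $G_v=\nabla^\perp G_0-\nabla\pi$, where
\[
G_0=\ep D\chi_0+\Delta^{-1}\nabla^\perp\cdot\Div\mathsf M,\qquad\pi=-\Delta^{-1}\Div\Div\mathsf M .
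\]
With $\mathbf G=(G_0,G_+,G_-)$, we define $\FF(X)=(\FF_1,\dots,\FF_5)$ by
\begin{align*}
\FF_1&=\partial_s\chi+\ep(\mathbf G-\av{\mathbf G}),\\
\FF_2&=\av\Sigma,\\
\FF_3&=\av{\tilde\kappa+\tfrac12|\wt|^2}-\tfrac14c_\pm-\kappa,\\
\FF_4&=\av{\tilde\varphi+(\tilde\kappa+\tfrac12|\wt|^2+\pi)\wt_v+\tilde S\bullet\wt}-\varphi,\\
\FF_5&=Q-\av{Q_1}\sin y .
\end{align*}
The values of $\FF$ lie in the space $\mathcal V$ of tuples $(f_1,\dots,f_5)$ of the following form. The function $f_1$ has $\av{f_1}=0$. The stress $f_2$ and the pairs $f_3,f_4$ depend only on $(x,t)$. The pair $f_5=\sum_nf_{5,n}\sin ny$ is a finite sum, with $\av{f_{5,1}}=0$ and with $f_{5,n}$ vanishing outside the windows for $n\ge2$.

\medskip
\noindent\emph{Step 3: Solving the equations for the profiles.}
Formally set $\ep=0$, $\zeta=\mathsf t_j$ and $S=\kappa=\varphi=0$ in $\FF$. Then
\[
Q=-(\Psi_s\Psi_{yy}+\Theta_s\Theta_{yy})/\sin y,
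\]
and $X=0$ is a zero of the resulting map. Indeed $a^2+\rho_\pm^2=c_\pm$, the functions $a\rho_\pm$ are odd, and $\sum_{j=0}^3\mathsf t_j\otimes\mathsf t_j=2\,\mathrm{Id}$. Let $\mathcal L$ be the linearization of this map at $X=0$. Writing $\mathsf t=\mathsf t_j$ on the $j$-th window, we have
\begin{gather*}
\mathcal L_1X=\dot\chi,\qquad(\mathcal L_2X)_v=\av{a\psi_1\,\mathsf t\otimes\mathsf t},\qquad(\mathcal L_2X)_\pm=\tfrac12\av{(a\vartheta_{\pm,1}+\rho_\pm\psi_1)\mathsf t},\\
\mathcal L_3X=\tfrac12\av{a\psi_1+\rho\vartheta_1},\qquad\mathcal L_4X=\tfrac14\av{((3a^2+\rho^2)\psi_2+2a\rho\vartheta_2)\mathsf t},\\
(\mathcal L_5X)_n=a\dot\psi_n+n^2\dot a\psi_n+\rho\dot\vartheta_n+n^2\dot\rho\vartheta_n .
\end{gather*}

\begin{prop}[Linear problem]\label{linear}
The operator $\mathcal L$ has a linear right inverse $\mathcal L^{-1}$ on $\mathcal V$, acting at each fixed $(x,t)$. On data of bounded degree in $y$ it preserves the classes $\OO(A)$.
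\end{prop}

\begin{proof}
Let $g_1,\dots,g_r$ be tame and linearly independent on $[-\frac14,\frac14]$. Then the matrix $(\int\omega g_ig_k)$ is invertible. So the integrals $\int g_i\psi_n\dd s$ can be prescribed by taking $\psi_n$ in the span of the $\omega g_i$. We use this in each window, translated to $[-\frac14,\frac14]$. We also use that the $\mathsf t_j$ span $\R^2$ and the $\mathsf t_j\otimes\mathsf t_j$ span the symmetric matrices. The equation $\dot\chi=f_1$ is solved by integration, and the remaining equations decouple in $n$.

\emph{The mode $n=1$.} The pair $\eta=a\psi_1+\rho\vartheta_1$ is determined by $\dot\eta=f_{5,1}$ and $\av\eta=2f_3$. Substitute $\vartheta_1=(\eta-a\psi_1)/\rho$. To solve $\mathcal L_2X=f_2$, it then suffices to prescribe in each window the integrals of $\psi_1$ against
\[
a,\qquad(c_+-2a^2)/\rho_+,\qquad(c_--2a^2)/\rho_- .
\]
The first function is odd. The other two are even and their ratio is not constant. So the three are independent.

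\emph{The modes $n\ge2$.} Let $\nu=n^2$. Since $\rho\dot\rho=-a\dot a$, the solution of $(\mathcal L_5X)_n=f_{5,n}$ that vanishes to the left of the window is
\begin{equation}\label{theta}
\vartheta_{\pm,n}=-\frac{a\psi_n}{\rho_\pm}+\rho_\pm^{-\nu}\int_{-1/4}^s\big(\rho_\pm^{\nu-1}f_{5,n,\pm}-(\nu-1)c_\pm\dot a\rho_\pm^{\nu-3}\psi_n\big).
\end{equation}
It vanishes to the right of the window when the integrals of $\psi_n$ against $\dot a\rho_+^{\nu-3}$ and $\dot a\rho_-^{\nu-3}$ take suitable values. These two functions are independent, because $\nu\ne3$ and $\rho_+/\rho_-$ is not constant. This settles $n\ge3$.

For $n=2$ we must also solve $\mathcal L_4X=f_4$. Let $P_\pm(s)=\int_s^{1/4}a\rho_\pm^{-3}$. By \eqref{theta} and Fubini's theorem, up to terms determined by $f_{5,2}$,
\[
\int\big((3a^2+\rho_\pm^2)\psi_2+2a\rho_\pm\vartheta_{\pm,2}\big)\dd s=c_\pm\int(1-6\dot a\rho_\pm P_\pm)\psi_2\dd s .
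\]
It remains to show that the four functions $\dot a\rho_\pm$ and $1-6\dot a\rho_\pm P_\pm$ are independent. Suppose that
\[
\sum_\pm\big(\alpha_\pm\dot a\rho_\pm+\beta_\pm(1-6\dot a\rho_\pm P_\pm)\big)=0 .
\]
Evaluation at $s=\frac14$ gives $\beta_-=-\beta_+$. Assume $\beta_+\ne0$, and take an interval on which $a\dot a\ddot a\ne0$. There $\rho_+(P_++d_+)=\rho_-(P_-+d_-)=:V$ for some constants $d_\pm$. Differentiating $V/\rho_\pm$ gives $\rho_\pm^2\dot V=-a(1+V\dot a)$ for both signs. Since $\rho_-^2-\rho_+^2=1$, we get $\dot V=0$ and then $V\dot a=-1$. This contradicts $\ddot a\ne0$. So $\beta_\pm=0$, and then $\alpha_\pm=0$.

The resulting operator consists of integrations in $s$ and multiplications by tame functions of $s$. These commute with $D$ and $\nabla$, and preserve $\OO(A)$.
\end{proof}

\begin{prop}[Profiles]\label{profiles}
There is $X\in\OO(\ep)$, of degree at most $C$ in $y$, such that $\xi_j-k_j\in\OO(\ep^2)$ and
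\begin{gather}
\DD\tilde Z+\Div(\tilde S+(p+\pi)\Id)\equiv0,\label{mom}\\
\DD\tilde\kappa+\tilde S:\nabla\tilde Z+\Div\tilde\varphi\equiv-\mu,\label{en}\\
H\bullet W_y\equiv-2\mu\sin^2y .\label{work}
\end{gather}
\end{prop}

\begin{proof}
Let $X,X'\in\OO(\ep)$ with $X-X'\in\OO(\ep^k)$. Apply Lemma \ref{calc}(iv) to \eqref{xi} and to the difference of two such equations. This gives $\xi_j-k_j\in\OO(\ep^2)$ and $\xi_j-\xi_j'\in\OO(\ep^{k+2})$.

Put $\mathcal N=\FF-\mathcal L$. It is a finite sum of multilinear expressions in $X$, $\zeta-\mathsf t$, $\nabla Z$, $S$, $\kappa$, $\varphi$. They are built from the operators in $\mathcal Y$, the operators $\partial_i\partial_k\Delta^{-1}$, means in $s$, tame functions of $s$, and linear maps of trigonometric polynomials. All of these preserve the classes. By the definition of $\mathcal L$, each term has at least one of the following properties: it has an explicit factor $\ep$; it contains $\zeta-\mathsf t$; it is at least quadratic in $X$; or it is one of $-S,-\kappa,-\varphi$. With \eqref{data}, this gives
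\[
\mathcal N(0)\in\OO(\ep),\qquad\mathcal N(X)-\mathcal N(X')\in\OO(\ep^{k+1}).
\]
Let $X_0=0$ and $X_{k+1}=X_k-\mathcal L^{-1}\FF(X_k)$. Then $\FF(X_{k+1})=\mathcal N(X_{k+1})-\mathcal N(X_k)$. By induction, $X_k\in\OO(\ep)$ and $\FF(X_k)\in\OO(\ep^{k+1})$. We take $X=X_L$, so that $\FF(X)\equiv0$. Each solution of \eqref{xi} uses times within distance $\ep^2$. Altogether we use times within distance $(L+1)\ep^2\le1$, and we shorten the time interval by this amount at each end.

Since $\av\chi=0$ and $\av\Sigma\equiv0$, we have $\av{\mathbf G}\equiv0$. So $\FF_1\equiv0$ gives $\ep^{-2}\partial_s\wt+G+\Div(\pi\Id)\equiv0$. Adding the first equation of \eqref{sub} yields \eqref{mom}. The same relation is \eqref{weq} with $\mathsf D=\ep^{-2}\partial_s+D$, $w=\wt$, $S'=\tilde S$ and $r\equiv0$. Average \eqref{id} in $s$, and use $\av\wt=0$ and $\av{\DD\tilde\kappa}=D\av{\tilde\kappa}+\Div\av{\tilde\kappa\wt_v}$. Together with $\FF_2,\FF_3,\FF_4\equiv0$ and $\Id:\nabla Z=0$, this gives
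\[
\av{\DD\tilde\kappa+\tilde S:\nabla\tilde Z+\Div\tilde\varphi}\equiv D\kappa+S:\nabla Z+\Div\varphi=-\mu .
\]
By \eqref{meanwork}, $\av{Q_1}\equiv-2\ep^2\mu$. Now $\FF_5\equiv0$ gives \eqref{work}, and its mean in $y$ is \eqref{en}.
\end{proof}

Outside the windows we have $W=(0,\mathsf r\cos y)$ with the pair $\mathsf r=\rho+\vartheta_1\ge1$. There \eqref{en} reads $\frac14\DD\mathsf r^2\equiv-\mu$. So for large $L$,
\begin{equation}\label{Dr}
\DD\mathsf r\in\OO(\ep^{2N})\qquad\text{outside the windows.}
\end{equation}

\medskip
\noindent\emph{Step 4: The Nash perturbation and the new errors.}
Choose $\lambda\in[\ep^{-2N},2\ep^{-2N}]$ with $\lambda/\ell\in\NN$, and put $h=\lambda^{-1/2}$. We now regard $s$ as a real variable and use one phase variable $y_j\in\TT$ for each $j\in\ZZ$. A \emph{cell function} is a smooth function of $(x,t,s,(y_j))$ that involves only the phase $y_j$ when $|s-j|\le\frac13$, and only $y_j,y_{j+1}$ when $j\le s\le j+1$. The bar is the mean over all phases. We write $\OO_h$ for the class \eqref{class} with $\mathcal Y=\{D,\partial_1,\partial_2,h\partial_s,h\partial_{y_j}\}$, and from now on $\equiv$ refers to $\OO_h$. Put
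\[
\nabla^\lambda=\nabla+\lambda\sum_j\xi_j\partial_{y_j},\qquad f^\sharp(x,t)=f\big|_{y_j=\lambda\phi_j,\ s=t/\ep^2}.
\]
Then $f^\sharp$ is periodic in $x$, and
\begin{equation}\label{chain}
\nabla f^\sharp=(\nabla^\lambda f)^\sharp,\qquad(\partial_t+\tilde v^\sharp\cdot\nabla)f^\sharp=(\DD f)^\sharp .
\end{equation}

\smallskip
\noindent\textbf{Inverse divergence.} For $j\le s\le j+1$, let $\xi^*_1,\xi^*_2\in\OO(1)$ be the basis dual to $\xi_j,\xi_{j+1}$. Let $f$ be a scalar cell function with $\ol f=0$. Write $f=f_1(y_j)+f_2(y_{j+1})+f_3$, where $f_1$ and $f_2$ are the means of $f$ in the other phase, and put
\[
\RR_0f=\frac{\xi_j}{|\xi_j|^2}\partial_{y_j}^{-1}f_1+\frac{\xi_{j+1}}{|\xi_{j+1}|^2}\partial_{y_{j+1}}^{-1}f_2+\xi_1^*\,\partial_{y_j}^{-1}f_3 .
\]
Next let $f$ be $\R^4$-valued, with $f_v$ supported in the windows. We define the lower rows of the stress $\RR_0f$ by the same formula. In the $j$-th window its upper block is $|\xi_j|^{-2}(g\otimes\xi_j+\xi_j\otimes g-(g\cdot\xi_j)\mathrm{Id})$ with $g=\partial_{y_j}^{-1}f_v$. In both cases $\RR_0f$ is a mean-free cell function, and $\Div^\lambda\RR_0f=\lambda f+\Div\RR_0f$. Iterating as in \cite{BMNV}, we put
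\[
\RR_\lambda=\lambda^{-1}\RR_0\sum_{k=0}^{L}(-\lambda^{-1}\Div\RR_0)^k .
\]
If $f\in\OO_h(A)$ and $\ol f=0$, then $\ol{\RR_\lambda f}=0$ and
\begin{equation}\label{Rl}
\RR_\lambda f\in\OO_h(A\lambda^{-1}),\quad\RR_\lambda f-\lambda^{-1}\RR_0f\in\OO_h(A\lambda^{-2}),\quad\Div^\lambda\RR_\lambda f-f\in\OO_h(A\lambda^{-L}).
\end{equation}
These operators act at fixed $s$.

\smallskip
\noindent\textbf{The perturbation.} For $|s-j|\le\frac13$ we put $y=y_j$ and
\[
w=W+\lambda^{-1}\big(|k_j|^{-1}\nabla^\perp\Psi,0,0\big),\qquad S^\sw=0,\quad\kappa^\sw=0,\quad\varphi^\sw=0 .
\]
Here $w_v=(\lambda|k_j|)^{-1}(\nabla^\lambda)^\perp\Psi$. Hence
\begin{equation}\label{wv}
\Div^\lambda w_v=0,\qquad w_v\cdot\nabla^\lambda=w_v\cdot\nabla-(\zeta\cdot\nabla\Psi)\partial_{y_j}\quad\text{on cell functions.}
\end{equation}
For $j+\frac14\le s\le j+\frac34$ we evaluate the functions of Lemma \ref{switch} at $(s-j,y_j,y_{j+1})$ and put
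\[
w=(0,\mathsf r\,\Gamma_h),\qquad S^\sw_\pm=\frac{\mathsf r_\pm}{\ep^2\lambda}\sum_iJ_{h,i}\,\xi_i^*,\qquad\kappa^\sw=\mathsf r^2\mathsf k_h,\qquad\varphi^\sw=\frac{\mathsf r^2}{\ep^2\lambda}\sum_i\mathsf f_{h,i}\,\xi_i^*,
\]
with $S^\sw_v=0$. The two definitions agree where both apply. We obtain cell functions with $\ol w=0$, $\ol{S^\sw}=0$, $w\in\OO_h(1)$ and $\nabla^\lambda w\in\OO_h(\lambda)$.

\smallskip
\noindent\textbf{The new stress.} Put $Z'=\tilde Z+w$ and $D'=\DD+w_v\cdot\nabla^\lambda$. Define
\begin{align*}
\mathsf E&=\DD w+w_v\cdot\nabla\tilde Z+\Div^\lambda(w\otimes w_v)-\Div\ol{w\otimes w_v},\\
S'&=S^\sw-\RR_\lambda(\mathsf E+\Div^\lambda S^\sw)+\tilde S-\ol{w\otimes w_v},\\
\mathsf d&=\DD\kappa^\sw+S':\nabla^\lambda Z'+\Div^\lambda\varphi^\sw+\mu,\\
\kappa^{\mathrm m}&=\ol{\kappa^\sw+\tfrac12|w|^2}-\tilde\kappa,\qquad\varphi^{\mathrm m}=\ol{\varphi^\sw+\tfrac12|w|^2w_v+S'\bullet w}-\tilde\varphi .
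\end{align*}
Note that $\ol{\mathsf E}=0$ and that $\mathsf E_v$ is supported in the windows.

\begin{prop}[Estimates for the errors]\label{errors}
We have
\[
S',\ \mathsf d\in\OO_h(\ep^{-2}\lambda^{-1}),\qquad\kappa^{\mathrm m}\in\OO_h(\lambda^{-2}),\qquad\varphi^{\mathrm m}\in\OO_h(\ep^{-2}\lambda^{-3/2}).
\]
\end{prop}

\begin{proof}
First let $|s-j|\le\frac13$. All functions are then trigonometric polynomials in $y_j$, and we can use the class $\OO$. By \eqref{E} and \eqref{wv}, $E\in\OO(\ep^{-2})$ and $\mathsf E-E\in\OO(\ep^{-2}\lambda^{-1})$. The profile $W$ is even in $y_j$, while $w-W\in\OO(\lambda^{-1})$ is odd. So the quadratic and cubic means of $w$ differ from those of $W$ by $\OO(\lambda^{-2})$. This gives the bound for $\kappa^{\mathrm m}$. With \eqref{Rl} it also gives
\[
S'+\lambda^{-1}\RR_0E\in\OO(\ep^{-2}\lambda^{-2}).
\]
As $\RR_0E$ is odd, $\ol{S'\bullet w}\in\OO(\ep^{-2}\lambda^{-2})$, which gives the bound for $\varphi^{\mathrm m}$. Since $-(\RR_0E)\xi_j=H$,
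\[
S':\nabla^\lambda Z'-H\bullet W_y\in\OO(\ep^{-2}\lambda^{-1}).
\]
The bound for $\mathsf d$ now follows from \eqref{work} and $\mu\in\OO(\lambda^{-1})$.

Next let $j+\frac14\le s\le j+\frac34$. Here $w_v$, $\tilde S$ and $\tilde\varphi$ vanish, and $\tilde\kappa=\mathsf r^2/4$. By the first identity in \eqref{swid} and by \eqref{Dr},
\[
\mathsf E+\Div^\lambda S^\sw=(0,\Gamma_h\DD\mathsf r)+\Div S^\sw\in\OO_h(\ep^{-2}\lambda^{-1}).
\]
Hence $S'-S^\sw\in\OO_h(\ep^{-2}\lambda^{-2})$. Up to terms in $\OO_h(\ep^{-2}\lambda^{-1})$, we therefore have
\[
\mathsf d=\ep^{-2}\mathsf r^2\big(\partial_s\mathsf k_h+J_h\cdot\nabla_y\Gamma_h+\Div_y\mathsf f_h\big).
\]
This vanishes by the second identity in \eqref{swid}. The third identity gives $\kappa^{\mathrm m}=0$. Finally, $\ol{S^\sw\bullet w}=0$ by parity and $\varphi^\sw\in\OO_h(\ep^{-2}\lambda^{-1}h)$, which gives the bound for $\varphi^{\mathrm m}$.
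\end{proof}

\noindent\textbf{The new density and current.} By \eqref{Rl},
\begin{equation}\label{wfinal}
\DD w+w_v\cdot\nabla\tilde Z+\Div^\lambda(w\otimes w_v+S'-\tilde S)\equiv0 .
\end{equation}
This has the form \eqref{weq}, with $(\DD,\nabla^\lambda,\tilde Z,\tilde S)$ in place of $(\mathsf D,\nabla,Z,S)$ and with no pressure. Take the mean of \eqref{id} over the phases, and use $\ol w=0$ and $\ol{S'+w\otimes w_v}=\tilde S$. We obtain
\[
\ol{S':\nabla^\lambda Z'}\equiv\DD\ol{\tfrac12|w|^2}+\tilde S:\nabla\tilde Z+\Div\ol{\tfrac12|w|^2w_v+S'\bullet w}.
\]
Together with \eqref{en}, this gives $\ol{\mathsf d}\equiv\DD\kappa^{\mathrm m}+\Div\varphi^{\mathrm m}$. Define
\[
\kappa'=\kappa^\sw-\kappa^{\mathrm m},\qquad\varphi'=\varphi^\sw-\varphi^{\mathrm m}-\RR_\lambda(\mathsf d-\ol{\mathsf d})+\kappa^{\mathrm m}w_v .
\]
Since $\kappa^\sw w_v=0$, we have $D'\kappa'=\DD\kappa'-\Div^\lambda(\kappa^{\mathrm m}w_v)$. Using also \eqref{mom} and \eqref{wfinal}, we conclude that
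\begin{equation}\label{almost}
\begin{aligned}
r_1&:=D'Z'+\Div^\lambda(S'+(p+\pi)\Id)\equiv0,\\
r_2&:=D'\kappa'+S':\nabla^\lambda Z'+\Div^\lambda\varphi'+\mu\equiv0 .
\end{aligned}
\end{equation}
Proposition \ref{errors} and Lemma \ref{switch} give
\begin{equation}\label{sizes}
\nabla^\lambda Z'\in\OO_h(\ep^{-2N}),\quad S',\kappa'\in\OO_h(\ep^{2N-2}),\quad\varphi'\in\OO_h(\ep^{3N-2}),\quad Z'-Z\in\OO_h(1).
\end{equation}

\medskip
\noindent\emph{Step 5: The estimates at level $q+1$.}
Let $v'=(Z'_v)^\sharp$, and consider the family
\[
\mathcal Y'=\{\ep^{2N+3}(\partial_t+v'\cdot\nabla),\ \ep^{3N}\partial_1,\ \ep^{3N}\partial_2\}.
\]
By \eqref{chain}, its members act on cell functions as $\ep^{2N+3}D'$ and $\ep^{3N}\nabla^\lambda$. By \eqref{wv} and $\lambda/h\le C\ep^{-3N}$, these are combinations of $D,\partial_i,h\partial_s,h\partial_{y_j}$ with coefficients in $\OO_h(1)$. Write $\OO'$ for the class \eqref{class} of $\mathcal Y'$. Lemma \ref{calc}(ii) shows that $f\in\OO_h(A)$ implies $f^\sharp\in\OO'(A)$. Since $\ep^{2N+3}\nabla v'\in\OO'(1)$, Lemma \ref{calc}(iii) applies to $\mathcal Y'$.

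We omit $\sharp$ and remove the residuals in \eqref{almost}. Put $r_3=r_2-\RR r_1:\nabla Z'$ and
\begin{gather*}
Z_{q+1}=Z'-\fint Z',\qquad p_{q+1}=p+\pi,\qquad S_{q+1}=S'-\RR r_1,\\
\kappa_{q+1}=\kappa'-\int_0^t\!\fint r_3,\qquad\varphi_{q+1}=\varphi'-\nabla\Delta^{-1}r_3 .
\end{gather*}
We have $\fint v'=0$ and $\frac{\mathrm d}{\mathrm dt}\fint Z'=\fint r_1$. So this is an exact subsolution with rate $\mu$ and velocity $v'$. It is defined on the rescaled interval $I_{q+1}$, because $\tau_{q+1}\le\tau_q/2$. The operators $\RR$ and $\nabla\Delta^{-1}$ cost a factor $\ell^{-1}=\ep^{-N^2}$, and by \eqref{Urange} the time integral costs at most $C\ell^{-2}$. Hence the corrections to $S',\kappa',\varphi'$ lie in $\OO'(\ep^{L-c})$, with $c$ independent of $L$. We fix $L$ so large that \eqref{Dr} and Proposition \ref{errors} hold and $L-c\ge3N$. Then the bounds \eqref{sizes} hold for the new subsolution in the class $\OO'$. Also $v'\in\OO'(\ell^{-1/3})$.

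In the present units, $\ell_{q+1}$, $U_{q+1}$ and $\tau_{q+1}$ equal $\ep^{3N+1}$, $\ep^{N-3}$ and $\ep^{2N+4}$. So the operators in $\nn\cdot_{q+1}$ are $\ep Y$ with $Y\in\mathcal Y'$. If $f\in\OO'(A)$ and $C_N\ge C$, then
\[
\nn f_{q+1}\le A\sup_n\ep^nB^{C(n+1)}\le\ep^{-1}A .
\]
This gives
\begin{gather*}
\nn{\nabla Z_{q+1}}_{q+1}\le\ep^{-2N-1},\qquad\nn{S_{q+1}}_{q+1},\ \nn{\kappa_{q+1}}_{q+1}\le\ep^{2N-3},\\
\nn{\varphi_{q+1}}_{q+1}\le\ep^{3N-3},\qquad\nn{v'}_{q+1}\le\ep^{-1}\ell^{-1/3},\qquad\nn{Z_{q+1}-Z}_{q+1}\le\ep^{-1}.
\end{gather*}
Since $\ep_{q+1}\ge\ep^2$, the four bounds required in \eqref{ind} are at least $\ep^{-2N-4}$, $\ep^{2N-4}$, $\ep^{3N-7}$ and $\ep^{-10/3}\ell^{-1/3}$. So \eqref{ind} holds at level $q+1$, and so does the first bound in \eqref{incr}.

For the second bound, note that $\wt\in\OO(\ep^2)$ and $w\equiv\Div^\lambda\RR_\lambda w$ with $\RR_\lambda w\in\OO_h(\lambda^{-1})$. In the original units this gives $\|Z_{q+1}-Z_q\|_{C_tH^{-1}}\le B^C\ep^2U_q\le\ep^{3/2}U_q$.

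The construction consists of finitely many operations, each continuous in $C^\infty$. The only ones that are not local in time are the solution of \eqref{xi} and the integral from $0$ to $t$. This gives the last assertions and completes the proof of Proposition \ref{iter}. \qed

\appendix
\section{Technical tools}

The first lemma concerns the classes \eqref{class}. For estimates of the type (iii) with many material derivatives, compare \cite{Ise13}.

\begin{lem}[Derivative estimates]\label{calc}
\leavevmode
\begin{enumerate}
\item[(i)] If $f\in\OO(A)$, $g\in\OO(A')$ and $Y\in\mathcal Y$, then $fg\in\OO(AA')$ and $Yf\in\OO(A)$. If $Yg\in\OO(1)$ for all $Y\in\mathcal Y$ and $F$ is tame on the range of $g$, then $F\circ g\in\OO(1)$.
\item[(ii)] If each member of a finite family $\mathcal Y'$ is a combination of members of $\mathcal Y$ with coefficients in $\OO(1)$, then $\OO(A)$ is contained in the corresponding class of $\mathcal Y'$.
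\item[(iii)] Let $\Div v=0$ and $\hat\tau,\hat\ell>0$. Let $\mathcal Y$ consist of $\hat\tau(\partial_t+v\cdot\nabla)$, $\hat\ell\partial_1$, $\hat\ell\partial_2$ and possibly $\partial_s,\partial_y$, and let $\hat\tau\nabla v\in\OO(1)$. Suppose that $K$ is smooth on the torus minus the origin, and that
\[
\int|x|^k|\nabla^kK|\dd x\le A'e^{C(k+1)^2}\qquad\text{for all }k\ge0 .
\]
Then $f\in\OO(A)$ implies $K*f\in\OO(AA')$. In particular, on the torus of side $2\pi/\ell$, the operators $\fint$ and $\partial_i\partial_k\Delta^{-1}$ preserve $\OO(A)$, and $\nabla\Delta^{-1}$ maps it into $\OO(A/\ell)$.
\item[(iv)] Let $\mathcal Y=\{D,\partial_1,\partial_2,\partial_s\}$. Let $\nabla v$, a vector field $V$ and a matrix $\mathsf A$ lie in $\OO(1)$, and let $g\in\OO(A)$. Then the solution of
\[
\mathcal Tf:=\partial_sf+\ep^2(D+V\cdot\nabla)f=\ep^2\mathsf Af+g,\qquad f|_{s=j}=0,
\]
lies in $\OO(A)$ for $|s-j|\le1$, on the time interval shortened by $\ep^2$ at each end.
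\end{enumerate}
\end{lem}

\begin{proof}
A \emph{word} is a composition of members of $\mathcal Y$. Recall that $B\ge e^\sigma\ge e$. For each $C$ there is $C'$ such that
\[
M_{n+1}(C)\le M_n(C'),\qquad C^{n+1}(n+1)^nM_n(C)\le M_n(C').
\]
Moreover $\prod_iM_{n_i}(C)\le M_n(2C)$ if there are at most $n+1$ factors and $\sum n_i\le n$. Parts (i) and (ii) follow, since the Leibniz and chain rules expand a word of length $n$ into at most $C^{n+1}(n+1)^n$ such products.

For (iii) and (iv) we use the implication
\begin{equation}\label{rec}
\eta_n\le C^{n+1}\Big(AM_n(C)+\sum_{k=1}^nM_k(C)\eta_{n-k}\Big)\ \text{ for all }n\quad\Longrightarrow\quad\eta_n\le AM_n(C').
\end{equation}
It follows by induction for large $C'$, because $M_k(C)M_{n-k}(C')\le e^{-(C'-C)n}M_n(C')$ for $1\le k\le n$ and $C'\ge2C$.

(iii) By scaling we may take $\hat\tau=\hat\ell=1$. Let $\eta_n$ be the maximum of $\|\mathsf W_1\partial_i\mathsf W_2v\|_0$ over words of total length at most $n$. Move $\partial_i$ to the right, using $[\partial_i,D]=\partial_iv\cdot\nabla$. This gives the hypothesis of \eqref{rec} with $A=1$. Hence $\|\nabla\mathsf Wv\|_0\le M_n(C)$ for words $\mathsf W$ of length $n$.

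By cutting off near the origin and passing to the limit, we may assume that $K$ is smooth. Let $\hat Y$ denote $Y$ acting in both variables $x,x'$; for instance $\hat D=\partial_t+v(x)\cdot\nabla_x+v(x')\cdot\nabla_{x'}$. Since $\Div v=0$,
\[
\mathsf W(K*f)(x)=\int\hat{\mathsf W}\big[K(x-x')f(x')\big]\dd x' .
\]
A non-empty word applied to $x-x'$ gives either zero or $(\mathsf W'v)(x)-(\mathsf W'v)(x')$ for a shorter word $\mathsf W'$. The latter is bounded by $|x-x'|\,\|\nabla\mathsf W'v\|_0$. So in the chain rule each $\nabla^kK$ comes with a factor $|x-x'|^k$, and the claim follows as in (i).

The Green function of the torus satisfies $|\nabla^k\mathcal G|\le C^kk!\,|x|^{-k}$ for $k\ge1$. Thus $K=\nabla\mathcal G$ has $A'=1/\ell$. With a cut-off $\varrho$ to the unit ball, we write
\[
\partial_i\partial_k\Delta^{-1}f=(\varrho\,\partial_i\mathcal G)*\partial_kf+\partial_k((1-\varrho)\partial_i\mathcal G)*f .
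\]
These kernels have $A'\le C(1+|\log\ep|)\le CB$, and this factor is absorbed in \eqref{class}.

(iv) Let $\eta_n$ be the maximum of $\|\mathsf Wf\|_0$ over words of length at most $n$, on the region swept by the characteristics issuing from $s=j$. If $\mathsf W$ does not contain $\partial_s$, then $\mathsf Wf=0$ at $s=j$. The commutators of $\mathcal T$ with $D$ and $\partial_i$ have the form $\ep^2V'\cdot\nabla$ with $V'\in\OO(1)$. So these $\mathsf Wf$ solve a system of transport equations. In it, the terms of order $n$ in $f$ have total coefficient at most $C(n+1)B^C\ep^2\le n+1$. The other terms are bounded by the right side of the hypothesis in \eqref{rec}. Gr\"onwall's inequality gives a bound of that form for $\mathsf Wf$.

If $\mathsf W$ contains $\partial_s$, move $\partial_s$ to the right and substitute the equation. This gives a bound of the same form plus $CB^C\ep^2\eta_n\le\frac12\eta_n$. Now \eqref{rec} completes the proof.
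\end{proof}

The second lemma turns stripes in one direction into stripes in another, with no work beyond the commutators of \cite{CET}.

\begin{lem}[Change of direction]\label{switch}
For $0<h\le\frac1{20}$ there are smooth scalars $\Gamma_h,\mathsf k_h$ and planar vector fields $J_h,\mathsf f_h$, depending on $(s,y)\in\R\times\TT^2$, with the following properties.
\begin{enumerate}
\item[(i)] $\Gamma_h=\cos y_1$ for $s\le\frac13$ and $\Gamma_h=\cos y_2$ for $s\ge\frac23$. In both ranges $J_h$, $\mathsf k_h$ and $\mathsf f_h$ vanish.
\item[(ii)] $\Gamma_h$ is even in $y$ and mean-free, $J_h$ is odd in $y$, and
\begin{equation}\label{swid}
\partial_s\Gamma_h+\Div_yJ_h=0,\qquad\partial_s\mathsf k_h+J_h\cdot\nabla_y\Gamma_h+\Div_y\mathsf f_h=0,\qquad\ol{\mathsf k_h+\tfrac12\Gamma_h^2}=\tfrac14 .
\end{equation}
\item[(iii)] Each of $\Gamma_h$, $\nabla_{s,y}\Gamma_h$, $J_h$, $h^{-1}\mathsf f_h$, $h^{-2}\mathsf k_h$ satisfies $\|(h\nabla_{s,y})^n\,\cdot\,\|_0\le e^{C(n+1)^2}$ for all $n$, with $C$ absolute.
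\end{enumerate}
\end{lem}

\begin{proof}
For $\varsigma\in[0,1]$ and $y\in[0,\pi]^2$, put
\[
l(y)=(1-\varsigma)y_1+\varsigma y_2,\qquad m(\varsigma,y)=\frac1\pi\big|\{y'\in[0,\pi]^2:\ l(y')\le l(y)\}\big| .
\]
Then $m(0,y)=y_1$ and $m(1,y)=y_2$. For $0<\varsigma<1$ the level sets of $m$ are parallel chords of the square. If $\mathsf c$ is the chord through $y$, then
\[
|\nabla_ym|=\frac{|\mathsf c|}\pi,\qquad\partial_\varsigma m=\frac1{\pi|\nabla l|}\int_{\mathsf c}(-1,1)\cdot(y-y')\dd\mathcal H^1(y').
\]
So $m$ is Lipschitz in $(\varsigma,y)$, and $\partial_\varsigma m$ has mean zero on each chord. Let $J_0$ be the unit tangent of the chords times the primitive of $-\partial_\varsigma m$ along the chord, starting from an endpoint. Then $J_0$ is bounded and vanishes at both ends of each chord. Integration by parts along the chords gives, for every smooth $F$,
\[
\partial_\varsigma F(m)+\Div_y(F'(m)J_0)=0 .
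\]
This holds against all smooth test functions on the closed square, with no boundary term. Extend $m$ to $\TT^2$ evenly in $y_1$ and in $y_2$, and extend $J_0$ as a vector field by the same reflections. The identity then holds on $\TT^2$, and $J_0(-y)=-J_0(y)$.

Let $\varsigma(s)$ equal $0$ for $s\le\frac25$, equal $1$ for $s\ge\frac35$, and be affine in between. Put $\Gamma=\cos m$ and $J=-\dot\varsigma\,(\sin m)J_0$. Then $\Gamma$ is Lipschitz and even, $J$ is bounded and odd, and
\begin{equation}\label{exact}
\partial_s\Gamma+\Div_yJ=0,\qquad\partial_s\tfrac12\Gamma^2+\Div_y(\Gamma J)=0 .
\end{equation}
In particular $\ol\Gamma=0$ and $\ol{\Gamma^2}=\frac12$ for all $s$.

Fix a tame bump of integral one supported in $|s|\le1$. Fix also an even Schwartz function of $y\in\R^2$ whose Fourier transform has compact support and equals $1$ on the unit ball. Let a subscript $h$ on $\Gamma$, $J$ or their products denote convolution with the product of these two kernels, rescaled to scale $h$. Put
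\[
\mathsf k_h=\tfrac12\big((\Gamma^2)_h-\Gamma_h^2\big),\qquad\mathsf f_h=(\Gamma J)_h-\Gamma_hJ_h .
\]
The convolution fixes $\cos y_i$ and $\cos^2y_i$, which gives (i). Convolving \eqref{exact} gives (ii). The bounds in (iii) for $\Gamma_h$, $\nabla\Gamma_h$ and $J_h$ follow from the boundedness of $\Gamma$, $\nabla\Gamma$ and $J$. Finally, $\mathsf k_h$ and $\mathsf f_h$ do not change when a constant is subtracted from $\Gamma$. To estimate their derivatives at a point, subtract the value of $\Gamma$ at that point. As $\Gamma$ is Lipschitz, each factor $\Gamma$ then contributes a factor $h$. This gives the remaining bounds.
\end{proof}

\end{document}
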